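\documentclass[a4paper,10pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{open}[thm]{Open Question}

\newcommand{\h}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cl}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Tr}{\operatorname{Tr}}
\newenvironment{pf}[1][Proof]{\par\medskip\noindent{\bf\emph{#1:}} }{\qed\par\medskip}

\title{\bf Hecke algebras of Neretin groups: $C^*$-completions, admissible representations and characters}
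\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Hecke algebras of the Neretin groups $\N_{d,k}$, which are Schlichting completions of the Higman--Thompson groups. We prove that a nontrivial irreducible unitary representation of $\N_{d,k}$ weakly contains the regular representation, or is induced from the stabilizer of a nonempty finite set of boundary points, or belongs to a new family which exists only for odd $d$. As applications we classify the admissible irreducible unitary representations of $\N_{d,k}$ and the characters of its Hecke algebra. We also show that the reduced norm is the smallest $C^*$-norm which a unitary representation can induce on these Hecke algebras.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

A group and a subgroup form a \emph{Hecke pair} when the subgroup is commensurable with all its conjugates. The Schlichting completion of such a pair consists of a totally disconnected locally compact group $G$ and a compact open subgroup $L$, and the \emph{Hecke algebra} of the pair is the corner $\h(G,L)=p_LC_c(G)p_L$ \cite{Tz,KLQ}. Every unitary representation of $G$ gives a $C^*$-seminorm on this algebra.

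In \cite{Pal} Palma constructs $C^*$-completions of crossed products by Hecke pairs, and proves that the reduced one is the smallest completion carrying the canonical conditional expectation. Even with trivial coefficients, one would like to know what else there is. Which representations fail to dominate the reduced norm? Which are \emph{admissible}, meaning that all their Hecke modules are finite dimensional? Which carry traces?

For reductive $p$-adic groups, and for closed groups of tree automorphisms which are two-transitive on the boundary \cite{HM}, every irreducible unitary representation is admissible. We consider instead the Hecke pair formed by the Higman--Thompson group $V_{d,k}$ and its subgroup of finitary tree automorphisms. Its completion is the Neretin group $\N_{d,k}$, a compactly generated simple group \cite{CDM}. Neretin constructed families of its representations \cite{Ner}. Caprace, Le Boudec and Matte Bon showed that it is not of type I \cite{CLM}, Morando that its regular representation is factorial \cite{Mor}, and Zheng that it has no nontrivial invariant random subgroups \cite{Zh}. We know of no earlier classification theorem for its representations.

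Our main result (Theorems \ref{reduced} and \ref{main}) is that every irreducible unitary representation $\pi$ of $\N_{d,k}$ satisfies at least one of the following:
\begin{itemize}
\item[i)] $\pi$ weakly contains the regular representation;
\item[ii)] $\pi$ is induced from the stabilizer of a nonempty finite subset of the boundary of the tree;
\item[iii)] $\pi$ is trivial, or $d$ is odd and $\pi$ is one of the \emph{determinantal representations} $\pi_{\beta,\rho}$.
\end{itemize}
The last family, constructed in Section \ref{detsec}, appears to be new. Its parameters are a unitary $\beta:\CC^{d+1}\to\Lambda^d\CC^{d+1}$ and an irreducible representation $\rho$ of the compact symmetry group of $\beta$.

Case i) holds exactly when $\pi$ is injective on $\h(G,L)$. Thus every $C^*$-completion of $\h(G,L)$ which is a quotient of $p_LC^*(G)p_L$ maps onto the reduced one, with no assumption about expectations. This is proved in Section \ref{redsec}.

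In Section \ref{admsec} we answer the other two questions. The admissible irreducible unitary representations are exactly
\[
\mathbf 1,\qquad \Lambda^j\varkappa_\chi\quad(j\geq1,\ \chi\in\mathbb T),\qquad \pi_{\beta,\rho}\quad(d\text{ odd}),
\]
where $\varkappa_\chi$ is a twisted Koopman representation on the boundary. Their characters, together with evaluation at the identity, are all the characters of the convolution algebra $C_c^\infty(\N_{d,k})$.

The proofs are guided by the equation $V\cong\Sym^dV$. A representation of $\N_{d,k}$ is a sequence of representations of symmetric groups which behaves like the sequence of tensor powers of a solution. Among finite dimensional super vector spaces the nonzero solutions are $\CC^{1|0}$, $\CC^{1|1}$ and, for odd $d$, $\CC^{0|d+1}$. They account for the three families above. We show that anything substantially larger grows under $\Sym^d$ until it produces the regular representation.

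Several ideas come from earlier work. Building representations as direct limits over subdivisions is due to Jones \cite{Jon}, and twisted Koopman representations of Thompson's groups were studied by Garncarek \cite{Gar}. Describing ideals by missing Young diagrams goes back to Formanek and Lawrence \cite{FL}. Recovering a compact group from permutations and a determinant is an idea of Doplicher and Roberts \cite{DR}. The closest analogues for the discrete Thompson groups are the classifications of characters by Dudko and Medynets \cite{DM} and of uniformly recurrent subgroups by Le Boudec and Matte Bon \cite{LM}.

\section{Preliminaries}

In this section we fix notation and translate representations of Neretin groups into the language of symmetric groups.

\subsection{Hecke algebras}

Let $G$ be a second countable totally disconnected locally compact group, $\h(G)=C_c^\infty(G)$ its convolution algebra and $\lambda_G$ its regular representation. Representations are unitary and continuous. The space of $\pi$ is denoted $\HH$, and we often omit $\pi$ from formulas. For a compact subgroup $L$ we write $p_L$ for the projection onto $\HH^L$. When $L$ is open it comes from an element $p_L\in\h(G)$, and $\h(G,L)=p_L\h(G)p_L$.

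\begin{df}
A representation $\pi$ is \emph{admissible} if $\dim\HH^L<\infty$ for every compact open $L$. It is \emph{Hecke-finite} if every such $p_L$ is a finite projection of $\pi(G)''$, that is, if the $\pi(G)'$-module $\HH^L$ is not isomorphic to a proper closed submodule. A \emph{character} of $\h(G)$ is a functional $\Tr\circ\,\pi$, where $\pi$ is a Hecke-finite factor representation and $\Tr$ is a faithful normal semifinite trace on $\pi(G)''$.
\end{df}

We use Mackey's imprimitivity theorem \cite[Chapter 6]{Fol} in the following form. For a closed subgroup $M$ of a locally compact group $G$, induction is an equivalence between representations of $M$ and representations of $G$ equipped with a covariant spectral measure on $G/M$.

\subsection{Neretin groups}

Let $d\geq2$, $k\geq1$ and $Z=\{1,\dots,k\}\times\{1,\dots,d\}^{\mathbb N}$. A \emph{ball of depth $m$} is a set obtained by fixing the first coordinate and the next $m$ letters. It has $d$ \emph{children}, and it is the boundary of a rooted $d$-ary tree. A \emph{similarity} between two balls is a map induced by an isomorphism of these trees. A \emph{partition} is always a finite partition into balls, and $\PP_m$ is the partition into balls of depth $m$.

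The Neretin group $G=\N_{d,k}$ consists of the homeomorphisms of $Z$ which are similarities on the balls of some partition. For a clopen set $U$, let $G_U$ be the subgroup supported in $U$. For a ball $B$ we have $G_B\cong\N_{d,1}$, and we let $K_B\subseteq G_B$ be the group of self-similarities. The compact open subgroups $K_\PP=\prod_{B\in\PP}K_B$ form a base at the identity. For each $j$, the group $G$ is transitive on the $j$-element subsets $F\subseteq Z$. We write $G_{(F)}$ for the setwise stabilizer.

A \emph{swap} is an involution which exchanges two disjoint balls by similarities and fixes the rest of $Z$. It is a product of swaps of arbitrarily small balls.

\begin{lemma}\label{swaps}
The swaps generate a dense subgroup of $G$. The same holds in each $G_U$.
\end{lemma}

\begin{pf}
Swaps of sibling balls generate a dense subgroup of each $K_B$. So the closed subgroup $G'$ generated by swaps contains all elements which permute a partition by similarities. Let $g$ map a partition with $n$ balls onto another by similarities. If $n=k$ then $g\in G'$. Otherwise each partition contains all the children of some ball. After multiplying by an element of $G'$, we may assume that $g$ matches these two families. It is then a similarity on the parent, and we conclude by induction on $n$. Finally, $G_U$ is itself a Neretin group.
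\end{pf}

Subdividing one root identifies $\N_{d,k}$ with $\N_{d,k+d-1}$. From now on $1\leq k\leq d-1$, and congruences are modulo $d-1$. The sizes of partitions are then the integers $n\geq1$ with $n\equiv k$.

\subsection{Symmetric groups}

A \emph{shape} $\mu$ is a Young diagram, with rows $\mu_i$ and columns $\mu_i'$. We write $[\mu]$ for the corresponding irreducible $S_n$-module and $s_\mu\in\CC[S_n]$ for its central projection. Thus $h_n:=s_{(n)}$ is the symmetrizer. By Young's rule, $[\mu]$ has a nonzero vector fixed by $S_{\nu_1}\times S_{\nu_2}\times\cdots$ if and only if $\mu$ dominates $\nu$.

Let $V=\CC^{a|b}$ be a super vector space, with $S_n$ acting on $V^{\otimes n}$ according to the sign rule, and let $\Sym^nV$ be the fixed space. Let $\Sh(V)$ be the set of shapes appearing in the tensor powers of $V$. The hook theorem of Berele and Regev \cite{BR} states that
\[
\Sh(\CC^{a|b})=\{\mu:\mu_{a+1}\leq b\}.
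\]

\begin{lemma}\label{twoblock}
Let $\eta$ be a unit vector in a representation of $S_{a+b}$, fixed by $S_a\times S_b$. Let $J$ be the sum of the $ab$ transpositions between the two blocks. Then $\eta=\sum_{i\leq\min(a,b)}\eta_i$, with $\eta_i$ of shape $(a+b-i,i)$, and
\[
J\eta_i=\big(ab-i(a+b+1-i)\big)\eta_i .
\]
If $\eta_i=0$ for $i>c$, each of these transpositions $t$ satisfies $\langle t\eta,\eta\rangle\geq1-c/a-c/b$.
\end{lemma}

\begin{pf}
The decomposition is Young's rule. The sum of all transpositions acts on $[\mu]$ by the sum of the contents of $\mu$, which for $(n-i,i)$ is $\binom n2-i(n+1-i)$. Now subtract $\binom a2+\binom b2$. For the last claim, note that $\langle t\eta,\eta\rangle=\langle J\eta,\eta\rangle/ab$.
\end{pf}

\subsection{Representations as functors}

Let $\cl$ be the linear symmetric monoidal $^*$-category generated by an object $X$ and a morphism $R:X\to X^d$, subject only to
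\[
R^*R=1,\qquad RR^*=h_d .
\]
Powers of objects and of projections are always tensor powers, and $X^n$ also denotes its own identity. The following is a version of Jones's construction \cite{Jon}.

\begin{prop}\label{functor}
The category of representations of $G$ is equivalent to the category of linear $^*$-functors $X^n\mapsto H_n$ $(n\geq1)$ from $\cl$ to Hilbert spaces with $H_n=0$ for $n\not\equiv k$. Here $H_n=\HH^{K_\PP}$ for any ordered partition $\PP$ with $n$ balls.
\end{prop}

\begin{pf}
The elements which carry one ordered partition $\PP$ onto another by similarities form a coset of $K_\PP$. So $H_n$ is well defined. Reordering gives the action of $S_n$. Subdividing the $i$-th ball gives an isometry $R_i:H_n\to H_{n+d-1}$ onto the vectors symmetric in its children. Subdivisions are compatible with reordering, and subdivisions of different balls commute. As $R_j$ also commutes with the symmetrizer $R_iR_i^*$, it commutes with $R_i^*$. These are the relations of $\cl$.

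Conversely, a functor assigns a Hilbert space $H_\PP$ to each partition, with compatible isometries for refinements. Let $\HH$ be the Hilbert space direct limit. An element $g$ acts through the bijections $\PP\to g\PP$, for $\PP$ fine enough. If $\QQ$ is obtained from $\PP$ by subdividing all balls $\ell$ times, induction on $\ell$ shows that the $K_\PP$-fixed part of $H_\QQ$ is $H_\PP$. Hence the action is continuous and $\HH^{K_\PP}=H_\PP$.
\end{pf}

For a projection $f$ of $\cl$ we write $H(f)$ for its range in the relevant $H_n$. If $\mathcal F$ is a set of projections, $f\preceq\mathcal F$ means that $f=\sum x_if_iy_i$ with $f_i\in\mathcal F$. This relation is transitive and compatible with tensor products. If $f\preceq\mathcal F$ and $H(f)\neq0$, then $H(f')\neq0$ for some $f'\in\mathcal F$.

\begin{df}
A projection $f\in\CC[S_n]$ \emph{occurs} in $\pi$ if $H(f\otimes X^u)\neq0$ for some $u\geq0$. A shape $\mu$ occurs if $s_\mu$ does. We call $\pi$ \emph{thin} if some shape does not occur in it.
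\end{df}

For disjoint balls $B_1,\dots,B_n$, let $f(B_1,\dots,B_n)$ be the operator on $\HH$ which averages over $\prod K_{B_i}$ and then applies $f$ by permuting these balls. Then $f$ occurs if and only if one of these operators is nonzero. A subdiagram of a shape which occurs also occurs.

Since $R^{\otimes n}$ identifies $H_{n+u}$ with the $(S_d)^n$-fixed part of $H_{dn+u}$, and the $(S_d)^n$-fixed part of $V^{\otimes dn}$ is $(\Sym^dV)^{\otimes n}$, we have:

\begin{lemma}\label{pleth}
\begin{itemize}
\item[i)] If all shapes in $\Sh(V)$ occur in $\pi$, so do all shapes in $\Sh(\Sym^dV)$.
\item[ii)] If $\xi\in H_n$ and $R^{\otimes n}\xi$ has only shapes in $\Sh(V)$, then $\xi$ has only shapes in $\Sh(\Sym^dV)$.
\end{itemize}
\end{lemma}

\section{The reduced completion}\label{redsec}

This section is devoted to the following result.

\begin{thm}\label{reduced}
Let $\pi$ be a representation of $G$ and $L$ a compact open subgroup. The following are equivalent:
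\begin{itemize}
\item[i)] $\pi$ weakly contains $\lambda_G$;
\item[ii)] $\pi$ is injective on $\h(G,L)$;
\item[iii)] $\pi$ is not thin.
\end{itemize}
In particular, a $C^*$-norm on $\h(G,L)$ which comes from a representation of $G$ dominates the reduced norm.
\end{thm}

The difficulty is that occurrence allows any number $u$ of extra balls, whereas we need vectors fixed by a given open subgroup. We first show how to absorb the extra balls.

\begin{df}
A projection $e$ of $\cl$ is \emph{$r$-small} if there are morphisms $v_1,\dots,v_r$ with target $X$ such that $v_i=v_ie$ and $v_i^*v_j=\delta_{ij}e$. We then put $e_i=v_iv_i^*$ and $e_0=1-\sum_{i\geq1}e_i$.
\end{df}

\begin{lemma}\label{seed}
For every $r$ there is a nonzero $r$-small projection in $\CC[S_n]$ for some $n=d^\ell$.
\end{lemma}

\begin{pf}
Subdividing $\ell$ times identifies $X$ with the average over the iterated wreath product $W\subseteq S_n$. So it suffices to find $\mu$ with $\dim[\mu]^W\geq r$ and to take a minimal projection under $s_\mu$. We have
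\[
\sum_\mu\dim[\mu]^W\dim[\mu]=\frac{n!}{|W|}\geq\frac{n!}{(d!)^n},\qquad \sum_\mu\dim[\mu]\leq\sqrt{2^nn!}\,.
\]
Hence $\max_\mu\dim[\mu]^W\to\infty$.
\end{pf}

\begin{lemma}\label{absorb}
Let $r>d$ and let $\mathcal F$ be the set of $r$-small projections. If $e\in\mathcal F$ and $u\equiv0$, then $e\otimes X^u\preceq\mathcal F$.
\end{lemma}

\begin{pf}
For $1\leq j\leq d$, let $g_j$ be the product of the commuting projections $h_{d-j}$ and $e_0^{d-j}$, omitted when $j=d$. For $I=\{i_1<\dots<i_j\}\subseteq\{1,\dots,r\}$ put
\begin{equation}\label{merge}
w_I=R^*(v_{i_1}\otimes\dots\otimes v_{i_j}\otimes g_j).
\end{equation}
Let $|I|=|I'|=j$, and expand $RR^*=h_d$ in $w_I^*w_{I'}$. As $e_0,\dots,e_r$ are orthogonal, a permutation contributes only if $I=I'$ and it fixes the first $j$ places. Therefore
\[
w_I^*w_{I'}=\delta_{II'}\frac{(d-j)!}{d!}\;e^j\otimes g_j .
\]
Since $\binom rj\geq r$, we get $e^j\otimes g_j\in\mathcal F$.

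Next, $h_{d-1}$ is the sum of the terms $h_{d-1}(e_{i_1}\otimes\dots\otimes e_{i_{d-1}})$. Suppose such a term has $j-1$ nonzero indices. After a permutation moving the zeros to the end, it factors through $e^{j-1}\otimes g_j$. Hence $e\otimes h_{d-1}\preceq\mathcal F$.

Finally, $X^{d-1}$ is equivalent to $h_d^{d-1}$. The rectangle with $d-1$ rows of length $d$ dominates the rectangle with $d$ rows of length $d-1$, so $h_d^{d-1}\preceq h_{d-1}^d$ by Young's rule. The lemma follows by applying the previous paragraph repeatedly.
\end{pf}

\begin{prop}\label{regular}
If $\pi$ is not thin, then $H_n$ contains the regular representation of $S_n$ for every $n\equiv k$.
\end{prop}

\begin{pf}
Take $r=\max(n,d+1)$ and $e$ as in Lemma \ref{seed}. Every nonzero projection in a symmetric group algebra occurs, so $H(e^n\otimes X^u)\neq0$ for some $u$. Since $d^\ell\equiv1$, we have $u\equiv0$. Lemma \ref{absorb} gives $e\otimes X^u\preceq X$, and so $H(e^{n-1}\otimes e_j)\neq0$ for some $0\leq j\leq r$.

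Choose distinct $i_1,\dots,i_{n-1}\in\{1,\dots,r\}\setminus\{j\}$. Then $H(e_{i_1}\otimes\dots\otimes e_{i_{n-1}}\otimes e_j)$ is nonzero, and a unit vector in it has an orthonormal $S_n$-orbit.
\end{pf}

\begin{pf}[Proof of Theorem \ref{reduced}]
Clearly i) implies ii).

ii) $\Rightarrow$ iii). If $x\in\h(G)$ is killed by $\pi$, then $p_Lx^*xp_L=0$, so $xp_L=0$. Thus $\h(G)\cap\ker\pi$ annihilates $\ell^2(G/L)$, and it suffices to show that $\ell^2(G/L)$ is not thin. By compactness, elements of $L$ change the depth of small balls by a bounded amount. Choose small disjoint balls $B_1,\dots,B_n$ with $K_{B_i}\subseteq L$, whose depths differ by more than this amount. No nontrivial permutation of them lies in $L$, so the $S_n$-orbit of $\delta_L$ is orthonormal.

iii) $\Rightarrow$ i). Let $L$ now be arbitrary, and let $\Phi=L\Phi L\supseteq L$ be compact and symmetric. We will find a vector whose diagonal coefficient equals $1_L$ on $\Phi$. It follows that $\pi$ weakly contains each $\ell^2(G/L)$, and hence $\lambda_G$.

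Choose $m$ and $r$ so that $K:=K_{\PP_m}\subseteq L$ and every $g\in\Phi$ is a similarity on each ball of $\PP_m=\{U_1,\dots,U_D\}$, changing its depth by at most $r$. Put $t_i=m+i(r+2)$ and $M=t_D+r+2$. For a ball $B$, let $O_B\subseteq G_B$ be the compact group which permutes its $d^2$ grandchildren by similarities. We claim that there is a $K$-fixed unit vector $\eta$ such that, for balls $B\subseteq U_i$,
\begin{equation}\label{marker}
p_{O_B}\eta=\begin{cases}0&\text{if $B$ has depth }t_i,\\ \eta&\text{if $B$ has depth in }[t_i+2,M-2].\end{cases}
\end{equation}

Take a nontrivial irreducible representation $\sigma$ of $S_{d^2}$ with a unit vector $v$ fixed by the proper subgroup $S_d\wr S_d$. Let $a_i=d^{t_i-m}$ and $b_i=d^{M-t_i-2}$. The group $Q_i=S_{b_i}\wr S_{d^2}\wr S_{a_i}$ permutes the balls of depth $M$ in $U_i$. It acts irreducibly on $\sigma^{\otimes a_i}$ through its quotient $S_{d^2}\wr S_{a_i}$. By Proposition \ref{regular}, the representation $\bigotimes_i\sigma^{\otimes a_i}$ of $\prod Q_i$ embeds in $\HH^{K_{\PP_M}}$. The image $\eta$ of $\bigotimes_iv^{\otimes a_i}$ has the required properties.

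Let $g\in\Phi\setminus K$. Then $gU_i$ meets $U_j$ for some $i\neq j$. Replacing $g$ by $g^{-1}$ if necessary, assume $i>j$. The ball $U_i\cap g^{-1}U_j$ has depth at most $m+r$, so it contains a ball $B$ of depth $t_i$. The depth of $gB\subseteq U_j$ lies in $[t_j+2,M-2]$. By (\ref{marker}), $p_{O_{gB}}$ fixes $\eta$ and kills $g\eta$. Hence $\langle g\eta,\eta\rangle=1_K(g)$ on $\Phi$, and $[L:K]^{-1/2}\sum_{l\in L/K}l\eta$ is the desired vector.
\end{pf}

\section{Determinantal representations}\label{detsec}

In this section we classify the representations in which $h_{d+2}$ does not occur, that is, those having only shapes with at most $d+1$ columns.

\begin{lemma}\label{even}
If $d$ is even, $h_{d+2}$ occurs in every nonzero representation.
\end{lemma}

\begin{pf}
We have $\Sym^d\CC^{0|d+1}=\CC^{d+1|0}$. If $h_{d+2}$ does not occur, Lemma \ref{pleth} shows that all shapes also have at most $d+1$ rows. So $H_n=0$ for large $n$.
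\end{pf}

For the rest of the section $d$ is odd and $V=\CC^{0|d+1}$. Thus $S_n$ acts on $V^{\otimes n}$ by permuting the factors and multiplying by the sign. The space $\Sym^dV$ is the ordinary exterior power $\Lambda^dV$, which is again odd of dimension $d+1$.

Let $\BB$ be the space of unitaries $\beta:V\to\Lambda^dV\subseteq V^{\otimes d}$. The group $\UU(V)$ acts on it by $u\cdot\beta=u^{\otimes d}\beta u^{-1}$. The stabilizer $\UU_\beta$ contains the scalars $\zeta$ with $\zeta^{d-1}=1$. For example, $\beta$ may be the Hodge star, and then $\UU_\beta\supseteq SO(d+1)$.

Since $\beta$ preserves parity, the assignment $X\mapsto V$, $R\mapsto\beta$ is a symmetric monoidal $^*$-functor on $\cl$. Its values on morphisms are $\UU_\beta$-equivariant.

\begin{df}
Let $\rho$ be an irreducible representation of $\UU_\beta$ with $\rho(\zeta)=\zeta^k$ whenever $\zeta^{d-1}=1$. The \emph{determinantal representation} $\pi_{\beta,\rho}$ is the admissible representation which corresponds, under Proposition \ref{functor}, to
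\[
H_n=\operatorname{Hom}_{\UU_\beta}(\rho,V^{\otimes n}).
\]
\end{df}

\begin{thm}\label{det}
Each $\pi_{\beta,\rho}$ is nonzero and irreducible. Two of them are equivalent if and only if their parameters $(\beta,\rho)$ are conjugate under $\UU(V)$. Every factor representation in which $h_{d+2}$ does not occur is a multiple of one of them.
\end{thm}

Let $\bar\cl$ be the quotient of $\cl$ by the tensor ideal generated by $h_{d+2}$. The representations under consideration are the functors on $\bar\cl$. By Schur--Weyl duality, $\CC[S_n]$ maps to $\bar\cl$ through $\operatorname{End}_{\UU(V)}(V^{\otimes n})$, so we may compute with permutations in the latter algebra.

Put $E=h_{d+1}$. It corresponds to the line spanned by a unit vector $\omega\in\Lambda^{d+1}V$, which is even. In $\bar\cl$ we have:
\begin{itemize}
\item[(D1)] The flip on $E\otimes E$ is the identity, and $E\otimes E\leq s_{(d+1,d+1)}$.
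\item[(D2)] There is a unitary $\phi:X\to X\otimes E^{d-1}$. It consists of $R^{\otimes d}R$ followed by an element of $\CC[S_{d^2}]$ realizing $\Lambda^d\Lambda^dV\cong V\otimes\det^{d-1}$.
\item[(D3)] There is a unitary $\delta:E\to E^d$. It consists of $R^{\otimes(d+1)}$ followed by an element of $\CC[S_{d(d+1)}]$ realizing $\Lambda^{d+1}\Lambda^dV\cong\det^d$.
\end{itemize}
Here a unitary between projections is a partial isometry with these initial and final projections. We move all factors $E$ to the right. By (D1) their order is irrelevant, and so is the choice of the factor to which $\delta$ is applied.

\begin{lemma}\label{tau}
There is a unitary $\tau:X\to X\otimes E^{d-1}$ in $\bar\cl$ such that $\tau\otimes E=X\otimes\delta$. The morphism $T:X^n\to X^n\otimes E^{d-1}$ obtained by applying $\tau$ to one factor does not depend on the factor.
\end{lemma}

\begin{pf}
Let $\tau$ be the composite
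\[
X\xrightarrow{\ \phi\ }X\otimes E^{d-1}\xrightarrow{\ \delta\ }X\otimes E^{2d-2}\xrightarrow{\ \phi^*\ }X\otimes E^{d-1}.
\]
In $\tau\otimes E$ we may apply $\delta$ to the additional factor instead. Then $\phi$ and $\phi^*$ cancel, which proves the first claim. On $X\otimes X$, with subscripts indicating the factor, the first claim gives $\phi_2\tau_1=\tau_1\phi_2=\delta\phi_2$. By definition $\phi_2\tau_2=\delta\phi_2$. So $\tau_1=\tau_2$.
\end{pf}

Call \emph{periodic sequence} a sequence $(Y_n)_{n\geq1}$ of representations of $S_n$ with shapes in $\Sh(V)$, together with $S_n$-equivariant unitaries $T$ from $Y_n$ onto the range of $X^n\otimes E^{d-1}$ in $Y_{n+d^2-1}$. Morphisms are uniformly bounded sequences of intertwiners commuting with $T$. Put
\[
\UU_0=\{u\in\UU(V):(\det u)^{d-1}=1\}.
\]

\begin{lemma}\label{SW}
The assignment $Y_n=(V^{\otimes n}\otimes\EE)^{\UU_0}$, with $T$ given by inserting $\omega^{\otimes(d-1)}$, is an equivalence from representations $\EE$ of $\UU_0$ to periodic sequences.
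\end{lemma}

\begin{pf}
Write $V^{\otimes n}=\bigoplus_\mu[\mu]\otimes V_\mu$, and define $\mu^+$ by $V_{\mu^+}=V_\mu\otimes\det^{d-1}$. The range of $X^n\otimes E^{d-1}$ in $[\mu^+]$ is $[\mu]$, and its range in the other shapes of $\Sh(V)$ is zero. So a periodic sequence amounts to multiplicity spaces $M_\mu$ and unitaries $M_\mu\to M_{\mu^+}$, that is, to one Hilbert space for each maximal chain $\mu,\mu^+,\mu^{++},\dots$.

The group $\UU(V)$ is generated by $\UU_0$ and its centre, and $\UU_0$ is the kernel of $\det^{d-1}$. Therefore $\mu\mapsto V_\mu|_{\UU_0}$ is a bijection from these chains to the irreducible representations of $\UU_0$. The inverse functor is $\EE=\bigoplus\overline{V_\mu}\otimes M_\mu$, with one $\mu$ from each chain.
\end{pf}

\begin{pf}[Proof of Theorem \ref{det}]
Under the functor $R\mapsto\beta$, the morphism $\delta$ sends $\omega$ to $\Delta(\beta)\omega^{\otimes d}$, for a continuous function $\Delta:\BB\to\mathbb T$. We have $\Delta(u\cdot\beta)=(\det u)^{d-1}\Delta(\beta)$. Hence $\UU_\beta\subseteq\UU_0$, and each $\UU(V)$-orbit meets $\BB_0=\Delta^{-1}(1)$ in exactly one $\UU_0$-orbit.

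Let $\EE$ be a representation of $\UU_0$ with a covariant spectral measure $P$ on $\BB_0$, such that each $\zeta$ with $\zeta^{d-1}=1$ acts by $\zeta^{-k}$. Then
\[
\mathbf b=\int\beta\otimes dP(\beta):V\otimes\EE\longrightarrow\Lambda^dV\otimes\EE
\]
is an equivariant unitary. Setting $H_n=(V^{\otimes n}\otimes\EE)^{\UU_0}$, and letting $R_i$ act by $\mathbf b$ on the $i$-th factor, we obtain a representation of $G$ in which $h_{d+2}$ does not occur. We show that this construction is an equivalence.

Since $\Delta=1$ on $\BB_0$, the morphism $T$ acts by inserting $\omega^{\otimes(d-1)}$. By Lemma \ref{SW}, an intertwiner between two such representations comes from a unique $\UU_0$-map $\EE\to\EE'$. The periodic sequences
\begin{equation}\label{shift}
n\mapsto H(X\otimes X^n),\qquad n\mapsto H(h_d\otimes X^n)
\end{equation}
correspond to $V\otimes\EE$ and $\Lambda^dV\otimes\EE$, and $R_1$ corresponds to $\mathbf b$. So the map $\EE\to\EE'$ intertwines the unitaries $\mathbf b$, and hence the spectral measures.

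Conversely, let $H$ be a functor on $\bar\cl$. By Lemma \ref{tau} it is a periodic sequence, so $H_n=(V^{\otimes n}\otimes\EE)^{\UU_0}$ for some $\EE$. Since $\tau$ may be applied to a ball other than the first, $R_1$ is a unitary between the periodic sequences (\ref{shift}). It is therefore given by an equivariant unitary $\mathbf b$. Compatibility with permutations shows that $R_i$ is $\mathbf b$ on the $i$-th factor. No sign appears, because $d$ is odd.

Subdivisions of the first two balls commute. By Lemma \ref{SW}, applied to $V\otimes V\otimes\EE$, the matrix entries of $\mathbf b$ commute. They then commute with the entries of $\mathbf b^{-1}=\mathbf b^*$, and so define a covariant spectral measure on $\BB$. The identity $\tau\otimes E=X\otimes\delta$ says that this measure is supported on $\BB_0$. The condition on scalars says that $H_n=0$ for $n\not\equiv k$. This proves the equivalence.

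In a factorial covariant representation, the invariant continuous functions on $\BB_0$ act as scalars, so $P$ is supported on a single orbit. By Mackey's theorem, $\EE$ is a multiple of $\Ind_{\UU_\beta}^{\UU_0}\bar\rho$ with $\rho$ irreducible. These induced covariant representations are irreducible and determine $(\beta,\rho)$ up to conjugacy. By Frobenius reciprocity they correspond to the $\pi_{\beta,\rho}$.
\end{pf}

\section{Thin representations}

We now prove the structure theorem. Together with Theorem \ref{reduced} it gives the result announced in the Introduction.

\begin{thm}\label{main}
Let $\pi$ be a thin factor representation of $G$. Then one of the following holds:
\begin{itemize}
\item[a)] $\pi$ is a multiple of the trivial representation;
\item[b)] $d$ is odd and $\pi$ is a multiple of some $\pi_{\beta,\rho}$;
\item[c)] $\pi=\Ind_{G_{(F)}}^G\sigma$ for a nonempty finite set $F\subseteq Z$, and the associated spectral measure takes its values in $\pi(G)''$.
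\end{itemize}
\end{thm}

\subsection{A bound on shapes}

\begin{prop}\label{bound}
If $\pi$ is thin, there is an integer $c$ such that
\begin{itemize}
\item[i)] no shape with $\mu_2\geq c$ occurs in $\pi$;
\item[ii)] $s_{(2,2)}^c\otimes h_{d+2}^c$ does not occur in $\pi$.
\end{itemize}
\end{prop}

\begin{pf}
We claim that $\mu_2$, $\min(\mu_1,\mu_2')$ and $\mu'_{d+2}$ are bounded on the shapes which occur. Otherwise all shapes in $\Sh(V)$ occur, for $V$ equal to $\CC^{2|0}$, $\CC^{1|2}$ or $\CC^{0|d+2}$ respectively. For $a\geq2$, the space $\Sym^d\CC^{a|0}$ is even of dimension greater than $a$. Also $\Sym^d\CC^{1|2}=\CC^{2|2}$. For $b\geq d+2$, the space $\Sym^d\CC^{0|b}$ is purely even or purely odd of dimension $\binom bd>b$. So the dimension tends to infinity under iteration of $\Sym^d$. By Lemma \ref{pleth} every shape occurs, a contradiction. This proves the claim, and i).

Let $o_V(\mu)$ be the least number of boxes one must remove from $\mu$ to reach $\Sh(V)$. For an even space $W$ of large dimension, it is the lowest degree in $W$ appearing in the Schur functor
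\[
\mathbb S_\mu(V\oplus W)=\bigoplus_\nu\mathbb S_\nu(V)\otimes\mathbb S_{\mu/\nu}(W).
\]
Consequently, if $\mathbb S_\mu$ is a summand of $\mathbb S_{\nu}\otimes\mathbb S_{\kappa}$, then $o_V(\mu)\geq o_V(\nu)+o_V(\kappa)$.

If the projection in ii) occurs, we thus get a shape $\mu$ which occurs and has $o_V(\mu)\geq c$ for both $V=\CC^{1|1}$ and $V=\CC^{0|d+1}$. Then $\mu_2\mu_2'\geq c$ and $\mu_1\mu'_{d+2}\geq c$. So one of the three bounded quantities is at least $\sqrt c$, which is impossible for large $c$.
\end{pf}

\subsection{Localization on the boundary}

\begin{df}
A family of projections $(P_B)$, indexed by balls, is \emph{local} if $P_B$ lies in the centre of $\pi(G_B)''$, if $P_B\leq P_{B'}$ for $B'\subseteq B$, and if $gP_Bg^{-1}=P_{gB}$ whenever $g$ is a similarity on $B$.
\end{df}

The projections $P_B^0$ onto the $G_B$-fixed vectors form a local family. So do the projections $P_B(f)$ onto the largest $G_B$-subrepresentation in which a given $f$ does not occur. For disjoint balls $B_i$,
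\begin{equation}\label{product}
\prod_i\big(1-P_{B_i}(f_i)\big)\neq0\quad\Longrightarrow\quad\bigotimes_if_i\text{ occurs in }\pi .
\end{equation}
Indeed, a nonzero vector in the range of the product has a $G_{B_1}$-translate which is not killed by $f_1$, acting on suitable balls inside $B_1$. Its image is still in the range of the other factors, so we can continue.

The projections of a local family commute. They have a joint spectral measure on the set of functions $\epsilon$ from balls to $\{0,1\}$. We push it forward to the closed subsets of $Z$ by
\[
\epsilon\longmapsto F=Z\setminus\bigcup\{B:\epsilon(B)=1\},
\]
and call the result the \emph{support measure} of the family.

\begin{lemma}\label{support}
Let $\pi$ be a factor representation. Suppose that the support measure of a local family does not vanish on the collection of finite sets. Then either case c) of Theorem \ref{main} holds, or $\prod_{B\in\PP_m}P_B\to1$ strongly.
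\end{lemma}

\begin{pf}
For clopen $U$, compactness shows that the measure of $\{F:F\cap U=\emptyset\}$ is the supremum of $\prod_{B\in\QQ}P_B$ over the partitions $\QQ$ of $U$. These events generate the Borel structure, so the support measure is covariant. Its values lie in $\pi(G)''$. By factoriality it is concentrated on the sets of a single finite cardinality $j$. If $j\geq1$, apply Mackey's theorem. If $j=0$, take $U=Z$.
\end{pf}

The next lemma is an instance of the Mautner phenomenon.

\begin{lemma}\label{hook}
Let $U$ be a ball, and let $\xi$ be a $K_U$-fixed unit vector in a representation of $G_U$ in which $(2,2)$ does not occur. For $\ell\geq1$, let $\QQ_\ell$ be the partition of $U$ into $d^\ell$ balls of equal depth. Then $\xi$ is fixed by all permutations of $\QQ_\ell$, and
\[
\sum_{B\in\QQ_\ell}\|(1-P_B^0)\xi\|^2\leq2d .
\]
\end{lemma}

\begin{pf}
Only shapes in $\Sh(V)$ occur, where $V=\CC^{1|1}$. The vectors of $V^{\otimes d^\ell}$ fixed by the iterated wreath product form the $\ell$-fold iterate of $\Sym^d$ on $V$. This has dimension two, and so it equals its subspace $\Sym^{d^\ell}V$. The first claim follows.

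Let $B$ and $C$ be balls in different children of $U$. Suppose these children contain $a$ balls of the depth of $B$ and $b$ balls of the depth of $C$, respectively. Then $\xi$ is fixed by $S_a\times S_b$. By Lemma \ref{twoblock} with $c=1$, any swap $t_C$ of $B$ and $C$ satisfies
\begin{equation}\label{swapest}
\langle t_C\xi,\xi\rangle\geq1-1/a-1/b .
\end{equation}
Fix $B\in\QQ_\ell$, so that $a=d^{\ell-1}$. Let $C$ shrink to a point, and let $\eta$ be a weak cluster point of $t_C\xi$.

If $s$ is a swap in $G_B$, then $t_Cst_C$ swaps two balls inside $C$. It is a product of three swaps, each exchanging one of these balls with an arbitrarily small ball in another child of $U$. By (\ref{swapest}), $\|st_C\xi-t_C\xi\|\to0$. By Lemma \ref{swaps}, $\eta$ is $G_B$-fixed. Thus $\|P_B^0\xi\|\geq\langle\eta,\xi\rangle\geq1-1/a$, and $\|(1-P_B^0)\xi\|^2\leq2/a$.
\end{pf}

\subsection{Gluing}

In the next two lemmas $\pi$ is thin and $c$ is as in Proposition \ref{bound}.

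\begin{lemma}\label{glue1}
A vector $\xi$ fixed by $G_B$ for all $B\in\PP_m$ is fixed by $G$.
\end{lemma}

\begin{pf}
Let $C\subsetneq B$ and $C'\subsetneq B'$ be balls, with $B\neq B'$ in $\PP_m$. They belong to partitions of $B$ and $B'$ of arbitrarily large sizes $a$ and $b$. The vector $\xi$ is fixed by $S_a\times S_b$. By Lemma \ref{twoblock} and Proposition \ref{bound} i), letting $a,b\to\infty$, every swap of $C$ and $C'$ fixes $\xi$. Now use Lemma \ref{swaps}.
\end{pf}

\begin{lemma}\label{glue2}
Let $d$ be odd and let $\HH'$ be the range of $\prod_{B\in\PP_m}P_B(h_{d+2})$. Then $h_{d+2}$ does not occur in the subrepresentation generated by $\HH'$.
\end{lemma}

\begin{pf}
Let $\Sigma$ be a set of $d+2$ disjoint balls of depth at least $m+2$, and let $h_\Sigma$ be its symmetrizer. We first show that $h_\Sigma$ kills $\HH'$.

It suffices to treat a unit vector $\xi\in\HH'$ fixed by $K_\QQ$, where $\QQ\supseteq\Sigma$ is a partition refining $\PP_m$. As $d+2<d^2$, each $B\in\PP_m$ contains a ball of $\QQ\setminus\Sigma$. Fix $t\geq1$ and apply (D2) repeatedly to these spare balls. This operation and its adjoint commute with $h_\Sigma$. We obtain a unit vector $\eta\in\HH'$ with $\|h_\Sigma\eta\|=\|h_\Sigma\xi\|$ such that each $B$ contains at least $t+2c$ disjoint \emph{rows}. Here a row is a set of $d+1$ balls, disjoint from $\Sigma$, in which $\eta$ is symmetric. By (D1), $\eta$ is unchanged when rows in the same $B$ are exchanged.

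Fix $B_0\in\PP_m$ and let $B\neq B_0$. Let $S_{2t}$ permute $t$ rows from $B$ and $t$ rows from $B_0$, and decompose $\eta=\sum\eta_i$ as in Lemma \ref{twoblock}. Suppose $\eta_i\neq0$ for some $i\geq c$. The $S_{2t}$-span of $\eta_i$ contains a nonzero vector antisymmetric in $c$ disjoint pairs of rows. Using (D1) on $2c$ unused rows of $B_0$, we find that $f^c\otimes s_{(d+1,d+1)}^c$ occurs in $\pi$, where $f\in\CC[S_{2d+2}]$ is the antisymmetric part of $E\otimes E$. But $f$ vanishes on tensor powers of $\CC^{0|d+1}$, so $f\preceq h_{d+2}\otimes X^d$. This contradicts Proposition \ref{bound} ii). By Lemma \ref{twoblock}, exchanging a row of $B$ with a row of $B_0$ therefore moves $\eta$ by at most $2\sqrt{c/t}$.

Let $C\in\Sigma$ lie in $B$, and let $\varrho$ be a row in $B$. Since $\eta\in\HH'$, the symmetrizer of $\varrho\cup\{C\}$ kills $\eta$. This means that
\[
\Big(1+\sum_{A\in\varrho}(A\,C)\Big)\eta=0 .
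\]
Replace $\varrho$ by a fixed row $\varrho_0$ in $B_0$, at the cost of an error of at most $2(d+2)\sqrt{c/t}$, and sum over $C$. If $J$ is the sum of the transpositions between $\varrho_0$ and $\Sigma$, we get
\[
\|(J+d+2)\eta\|\leq2(d+2)^2\sqrt{c/t}.
\]
The operator $J$ commutes with $h_\Sigma$. By Lemma \ref{twoblock} with $a=d+1$ and $b=d+2$, we have $J\geq-(d+1)$ on vectors symmetric in $\varrho_0$ and in $\Sigma$. Hence $\|h_\Sigma\eta\|\leq2(d+2)^2\sqrt{c/t}$. Letting $t\to\infty$ gives $h_\Sigma\xi=0$.

Now consider the vectors with open stabilizer which are killed by $h_\Sigma$ for all sets $\Sigma$ of $d+2$ sufficiently small disjoint balls. They form a $G$-invariant subspace whose closure contains $\HH'$. If such a vector lies in $H_n$, then after subdividing all balls many times it has only shapes in $\Sh(\CC^{0|d+1})$. Since $\Sym^d\CC^{0|d+1}\cong\CC^{0|d+1}$, Lemma \ref{pleth} ii) shows that the same was true in $H_n$. The lemma follows by density.
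\end{pf}

\begin{pf}[Proof of Theorem \ref{main}]
Consider the local family $P_B=P_B(s_{(2,2)})\vee P_B(h_{d+2})$. By (\ref{product}) and Proposition \ref{bound}, the product of $1-P_B$ over $2c$ disjoint balls is zero. So its support measure is concentrated on finite sets.

Assume that c) fails. By Lemma \ref{support}, there are $m$, a choice of $f_B\in\{s_{(2,2)},h_{d+2}\}$ for each $B\in\PP_m$, and a unit vector $\xi$ fixed by all $P_B(f_B)$. We may take $\xi$ with open stabilizer and then increase $m$, so that $\xi$ is $K_{\PP_m}$-fixed.

Suppose that some $f_B$ is $h_{d+2}$. By Lemma \ref{even}, $d$ is odd. By (D2) we can create $2c$ rows in $B$. If some $f_{B'}$ were $s_{(2,2)}$, then by Lemma \ref{hook} the resulting vector would be symmetric in arbitrarily many balls of $B'$. By (D1), $s_{(d+1,d+1)}^c\otimes h_{d+2}^c$ would occur, contrary to Proposition \ref{bound}. Hence all $f_B$ are $h_{d+2}$. By Lemma \ref{glue2} and factoriality, $h_{d+2}$ does not occur in $\pi$, and Theorem \ref{det} gives b).

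Suppose instead that all $f_B$ are $s_{(2,2)}$. Evaluate the support measure of $(P_B^0)$ in the state $\xi$. By Lemma \ref{hook}, the expected number of balls of depth $\ell$ meeting $F$ is bounded independently of $\ell$. So $F$ is almost surely finite. By Lemma \ref{support}, a nonzero vector is fixed by $G_B$ for all $B$ in some $\PP_\ell$. Lemma \ref{glue1} and factoriality give a).
\end{pf}

\section{Admissible representations and characters}\label{admsec}

In this section we apply Theorem \ref{main} to representations whose Hecke modules are finite.

\subsection{The admissible dual}

For $g\in G$ and $z\in Z$, let $n(g,z)$ be the depth of $gB$ minus the depth of $B$, for small balls $B\ni z$. For $\chi\in\mathbb T$, define $\varkappa_\chi$ on $L^2(Z)$, with the uniform measure, by
\[
(\varkappa_\chi(g)\xi)(gz)=(\sqrt d\,\chi)^{n(g,z)}\xi(z).
\]

\begin{thm}\label{adm}
The admissible irreducible representations of $\N_{d,k}$ are the trivial representation, the exterior powers $\Lambda^j\varkappa_\chi$ with $j\geq1$ and $\chi\in\mathbb T$, and, for odd $d$, the representations $\pi_{\beta,\rho}$. The only equivalences among them are those of Theorem \ref{det}.
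\end{thm}

Let $|F|=j\geq1$. The permutation of $F$ and the integers $n(g,z)$, for $z\in F$, define a continuous surjection $G_{(F)}\to\mathbb Z\wr S_j$. An element of the kernel preserves small balls around the points of $F$, and its restrictions to them tend to the identity as they shrink. So the kernel is the closure of the union of the groups $G_U$ with $U\cap F=\emptyset$. The representation induced from the character $(a_1,\dots,a_j;s)\mapsto\chi^{\sum a_i}\operatorname{sgn}(s)$ is $\Lambda^j\varkappa_\chi$.

For any $\pi=\Ind_{G_{(F)}}^G\sigma$ and compact open $L$, evaluating functions at representatives of the double cosets gives an isomorphism of $\sigma(G_{(F)})'$-modules
\begin{equation}\label{mackey}
\HH^L\cong\bigoplus_{g\in L\backslash G/G_{(F)}}\sigma^{G_{(F)}\cap g^{-1}Lg}.
\end{equation}

\begin{prop}\label{induced}
A Hecke-finite factor representation as in Theorem \ref{main} c) is a multiple of some $\Lambda^j\varkappa_\chi$.
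\end{prop}

\begin{pf}
By Mackey's theorem $\pi(G)'\cong\sigma(G_{(F)})'$. Thus $\sigma$ is factorial and the modules (\ref{mackey}) are finite.

Call a ball \emph{free} if it misses $F$. Let $\PP$ be a partition which separates the points of $F$ and has a free ball $C$. Let $B\in\PP$ meet $F$. Form $\PP'$ by subdividing $C$, and $\PP''$ by subdividing $B$. Writing $M_\PP$ for the space of $\sigma$-vectors fixed by $K_\PP\cap G_{(F)}$, we have
\[
M_{\PP'}^{S_d}=M_\PP=M_{\PP''}^{S_{d-1}},
\]
where $S_d$ permutes the children of $C$ and $S_{d-1}$ permutes the free children of $B$.

Some element of $G_{(F)}$ carries $\PP''$ onto $\PP'$ by similarities and sends the free children of $B$ to children of $C$. So $M_{\PP'}^{S_{d-1}}$ is isomorphic to its submodule $M_{\PP'}^{S_d}$. By finiteness they are equal. Conjugating by transpositions, a vector symmetric in these $d-1$ balls remains symmetric when any other free ball is added. Hence $M_\PP$ is fixed by all permutations of the free balls of $\PP'$. As $\PP$ is arbitrary, Lemma \ref{swaps} shows that $\sigma$ is trivial on each $G_U$ with $U\cap F=\emptyset$. So $\sigma$ factors through $\mathbb Z\wr S_j$.

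Let $j\geq2$ and take a partition $\PP$ with at least $j-1$ balls. Consider the $j$-element sets with two points in one ball and the others alone in distinct balls. They form infinitely many $K_\PP$-orbits, according to the distance between the two points. For each orbit, the subgroup in (\ref{mackey}) maps onto a conjugate of $\langle(1\,2)\rangle\subseteq\mathbb Z\wr S_j$. Finiteness forces $\sigma((1\,2))=-1$, and the same for all its conjugates.

In all cases $\sigma$ therefore has abelian image. Being factorial, it is a multiple of a character $\chi^{\sum a_i}\operatorname{sgn}(s)$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{adm}]
The algebra $\h(G,L)$ is infinite dimensional, so admissible representations are thin by Theorem \ref{reduced}. Theorem \ref{main} and Proposition \ref{induced} show that the list is exhaustive.

Consider (\ref{mackey}) for $\Lambda^j\varkappa_\chi$ and $L=K_\PP$. Suppose a $j$-element set has two points in one ball of $\PP$, and take a minimal subball containing two of its points. A suitable swap of two children of this subball preserves the set and acts by $-1$, so the summand vanishes. Therefore $\dim H_n=\binom nj$ for $n\equiv k$, and $\Lambda^j\varkappa_\chi$ is admissible.

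The group $G_B$ preserves no probability measure on $B$, because it is transitive on proper subballs. So a $G_B$-fixed vector of $\Lambda^j\varkappa_\chi$ is supported on the sets missing $B$. Conversely, all vectors with such support are fixed. Thus the projections $P_B^0$ generate the spectral measure, and every intertwiner respects that measure. Mackey's theorem gives irreducibility and pairwise inequivalence. Finally, the existence of $G_B$-fixed vectors shows that $h_{d+2}$ occurs, so these representations and the trivial one are not determinantal.
\end{pf}

\subsection{Characters}

\begin{thm}\label{char}
Up to positive scalars, the characters of $\h(G)$ are evaluation at the identity and the characters of the representations listed in Theorem \ref{adm}.
\end{thm}

Evaluation at the identity is the character of $\lambda_G$, which is a semifinite factor representation by \cite{Mor}. For the converse, let $\pi$ be a Hecke-finite factor representation. For a ball $B\neq Z$ put $\mathcal M_B=p_{K_B}\pi(G_B)''p_{K_B}$. These von Neumann algebras are nonzero and mutually conjugate.

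\begin{lemma}\label{typeII}
If $\mathcal M_B$ has no summand of finite type I, the character of $\pi$ is a multiple of evaluation at the identity.
\end{lemma}

\begin{pf}
Let $g$ map a ball $B$ of a partition $\PP$ by a similarity onto a different ball of $\PP$, and put $p=p_{K_\PP}$. For every $r$, the algebra $\mathcal M_B$ contains a unital system of $r\times r$ matrix units $x_{ij}$. Put $y_{ij}=gx_{ij}g^{-1}$. The two systems commute with each other and with $p$, so $\sum x_{ij}y_{ji}$ is a partial isometry. Moreover
\[
\Tr(pg)=\frac1r\sum_{i,j}\Tr(x_{ij}\,pg\,x_{ji})=\frac1r\Tr\Big(\sum_{i,j}x_{ij}y_{ji}\,pg\Big).
\]
Hence $|\Tr(pg)|\leq\Tr(p)/r$, and so $\Tr(pg)=0$.

Every $g\neq1$ admits such a $\PP$. The argument also applies to every element of $K_\PP g$ and every uniform subdivision of $\PP$. So the character vanishes on all functions supported in $K_\PP g$. It therefore vanishes on every $f\in\h(G)$ with $f(1)=0$.
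\end{pf}

\begin{lemma}\label{typeI}
If $\mathcal M_B$ has a summand of finite type I, then $\pi$ is thin.
\end{lemma}

\begin{pf}
For some $r>d$ there is a nonzero subrepresentation of $\pi|_{G_B}$ on which all $r$-small projections vanish. Take $e$ as in Lemma \ref{seed}. By Lemma \ref{absorb}, $e$ does not occur in this subrepresentation. So the local family $P_B=P_B(e)$ is nonzero. Its supremum is $G$-invariant, and equals $1$ by factoriality. With $B'$ and $B''$ running over the children of $B$, define
\[
Q_B^{(0)}=\prod_{B'}(1-P_{B'}),\qquad Q_B^{(i+1)}=\sum_{B'}Q_{B'}^{(i)}\prod_{B''\neq B'}P_{B''}.
\]
By induction, these are mutually orthogonal projections under $1-P_B$ which commute with $K_B$.

Suppose that $\pi$ is not thin, so that $e^{2d}$ occurs. Apply the morphism (\ref{merge}) with $I=\{1,\dots,d\}$ to each half of $e^{2d}$. For $i\geq1$, the projection $e_i$ acting on a ball $B'$ is orthogonal to $P_{B'}$. We thus obtain two disjoint balls and a nonzero vector which is fixed by $p_{K_B}Q_B^{(0)}$ for both of them.

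This vector is not killed by $P_C$ for some ball $C$. Shrinking $C$, we may assume that it misses one of the two balls, say $B$. Shrinking it further, we find a partition $\PP$ containing $B$ and $C$ for which the orthogonal projections
\[
q_i=Q_B^{(i)}P_C\,p_{K_\PP}\qquad(i\geq0)
\]
satisfy $q_0\neq0$.

Let $B_1,\dots,B_d$ and $C_1,\dots,C_d$ be the children of $B$ and $C$. Let $g$ be supported in $B\cup C$ and map $B,C_1,\dots,C_{d-1},C_d$ by similarities onto $B_1,B_2,\dots,B_d,C$ respectively. For $\xi\in q_i\HH$, the vector $g\xi$ is fixed by the stabilizer of $B_1$ in $K_B$. It is killed by $P_{B_1}$ and fixed by $P_{B_2},\dots,P_{B_d}$. So its $d$ translates under $K_B$ are orthogonal. It follows that $\sqrt d\,p_{K_B}g$ maps $q_i\HH$ isometrically into $q_{i+1}\HH$.

Thus $p_{K_\PP}$ dominates infinitely many orthogonal copies of $q_0$ in $\pi(G)''$, which contradicts its finiteness.
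\end{pf}

\begin{pf}[Proof of Theorem \ref{char}]
Either Lemma \ref{typeII} applies, or $\pi$ is thin by Lemma \ref{typeI}. In the second case, Theorem \ref{main} and Proposition \ref{induced} show that $\pi$ is a multiple of a representation listed in Theorem \ref{adm}.
\end{pf}

\section{Towards the primitive ideal space}

Theorem \ref{main} does not say which representations of $G_{(F)}$ appear in case c). All irreducible representations of $\mathbb Z\wr S_j$ do. The induced representation is irreducible by the argument in the proof of Theorem \ref{adm}. It is thin because, among $j+1$ disjoint pairs of balls, one pair misses any given $j$-element set, so that $s_{(1,1)}^{j+1}$ does not occur. We have not determined the remaining ones, which by Proposition \ref{induced} are never Hecke-finite.

\begin{open}
Which irreducible representations of $G_{(F)}$ induce thin representations of $G$, and when do two of these have the same kernel in $C^*(G)$?
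\end{open}

By Theorems \ref{reduced} and \ref{main}, an answer would complete the list of primitive ideals of $p_LC^*(G)p_L$ which meet the Hecke algebra nontrivially.

\end{document}
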